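# Metastability of Planar Potts Models at Fixed Temperature, Including the First-Order Transition Point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact exponential rate of the tunneling time, the relaxation time and the mixing time of the zero-field $q$-state Potts model on a two-dimensional torus of side $L$. The result holds for every $q$ and every fixed temperature at which phases coexist. For Glauber dynamics with $\beta>\beta_c$, these times are $e^{(2\tau+o(1))L}$, where $\tau$ is the surface tension. At the first-order point $\beta=\beta_c$, $q>4$, they are $e^{(\tau+o(1))L}$, for both Glauber and Swendsen–Wang dynamics. On the diagonally oriented torus this last rate is an explicit function of $q$. We also show that the successive transitions converge to a Markov chain. The proof rests on a sharp decoupling inequality that is uniform in the boundary spins. It uses neither monotonicity of the dynamics nor any expansion in $\beta$ or $q$.

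## 1. Introduction

A finite spin system with several equilibrium phases stays in one of them for a long time and then tunnels to another. The first task of the theory of metastability is to find the exponential order of this time, that is, to prove an Arrhenius law; see [BdH] for the general theory. We do this for the planar Potts model without external field, throughout the region of phase coexistence.

#### Metastability at vanishing temperature

Consider the Metropolis dynamics of the $q$-state Potts model on an $L\times L$ torus at inverse temperature $\beta$. For fixed $L$ and $\beta\to\infty$, Nardi and Zocca [NZ] showed that tunneling between ground states is governed by the energy barrier $2L+2$. The optimal paths are described in [BGN].

Kim and Seo [KS] let $L$ grow and proved that the mean tunneling time is $(\frac18+o(1))e^{(2L+2)\beta}$ as long as $e^\beta\gg L^3$. In that regime the Gibbs measure sits on the ground states, and the relevant configurations can be listed. They also observe that this description fails for smaller $\beta$ above the critical value $\beta_c=\log(1+\sqrt q)$, because entropy becomes essential.

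#### Metastability at fixed temperature

For fixed $\beta$ and $L\to\infty$, the energy barrier should be replaced by the free energy of a pair of interfaces. For the Ising model ($q=2$) with free boundary conditions, where one interface suffices, the exact rate was found by Martinelli [Ma] for large $\beta$ and in [CGMS] for all $\beta>\beta_c$. These proofs use the monotonicity of the Ising dynamics, as does the recent polynomial mixing theorem for plus boundary conditions [GG].

For $q\ge3$ the dynamics is not monotone. Moreover, for $q>4$ the transition is of first order [DGHMT], and a disordered phase coexists with the $q$ ordered ones at $\beta_c$. At this point even the Swendsen–Wang algorithm is exponentially slow. This was proved by Borgs, Chayes and Tetali [BCT] for large $q$, and by Gheissari and Lubetzky [GL] for all $q>4$. Physicists have long predicted that the rate is twice the order–disorder surface tension [BN, BJ]. To our knowledge, the best results for $q\ge3$, both at $\beta_c$ and at any fixed $\beta>\beta_c$, are bounds $e^{cL}\le t_{\rm mix}\le e^{CL}$ with constants that do not match [BCT, GL].

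#### Main results

We prove that $L^{-1}\log t_{\rm mix}$ converges to
$$
\Gamma=\begin{cases}2\tau&\text{if }\beta>\beta_c,\\ \tau&\text{if }\beta=\beta_c\text{ and }q>4,\end{cases}\tag{1.1}
$$
where $\tau$ is the surface tension between two ordered phases. The same constant governs the spectral gap and the transition times between phases. At $\beta_c$ it also governs the Swendsen–Wang dynamics.

The factor two has a simple explanation. At $\beta_c$, an interface between two colours splits into two order–disorder interfaces, each of tension $\tau/2$. It is therefore cheaper to melt the first colour completely before growing the second.

#### Challenges in the proof

The upper bound on the mixing time must exclude deep traps anywhere in the configuration space. Without monotonicity, there are no extremal configurations to which the question can be reduced. We prove instead the following static inequality for the Gibbs measure $\mu$. If $\beta>\beta_c$ and the bands $U,V$ cover the torus except for two thin gaps, then
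$$
\mu(\eta_U)\,\mu(\eta_V)\le e^{(2\tau+o(1))L}\,\mu(\eta_U,\eta_V)
$$
for *all* spin patterns $\eta_U,\eta_V$. Moving one gap around the torus turns this into a Poincaré inequality with the sharp constant.

To prove the inequality, we estimate the cost of cutting the torus along a line, uniformly in the spins at a distance. For $\beta>\beta_c$, these spins may send interfaces into the gap on every length scale. We use a pigeonhole argument to find one scale that carries few of them. At $\beta_c$, we need to know that a disordered layer can be thickened at subexponential cost, and we derive this from self-duality.

#### Remarks on related work

The thickening property is a form of wetting. Wetting is classical for large $q$ [MMRS], and the order–disorder interface for all $q>4$ is studied in [DGO]. We use neither result.

We borrow canonical paths from [JS], thin blocks from [Ma], and the comparison of Glauber and Swendsen–Wang dynamics from [Ul]. Reflection positivity was first applied to the Potts transition in [KoS]. Our bottleneck for $\beta>\beta_c$ is a coarse-grained version of the bridges of [NZ, KS]. The one at $\beta_c$ refines the idea in [GL] of enclosing open paths by dual ones. Relaxation within one Ising phase is studied in [GS].

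For $q=2$, the value $2\tau$ is the periodic counterpart of [CGMS], so our contribution is the case $q\ge3$. We do not identify the subexponential prefactor.

## 2. Model

### 2.1. Lattices

We use two embeddings $\mathbb G$ of the square lattice. The *straight* lattice is $\mathbb Z^2$. The *diagonal* lattice has vertex set $\mathbb Z^2\cup(\mathbb Z+\frac12)^2$, with $x$ adjacent to $x+(\pm\frac12,\pm\frac12)$. Both are invariant under integer translations and the symmetries of the square. In both cases the dual lattice is a translate of $\mathbb G$. All our proofs apply to both.

The torus is $\Lambda=\mathbb G/L\mathbb Z^2$. Distances are measured in the supremum norm. The *diameter* of a connected subset of the torus is that of a component of its lift to the plane, and may be infinite.

### 2.2. Potts and random-cluster models

Let $\Omega=\{1,\dots,q\}$ be the set of colours. The Gibbs measure on $\Omega^\Lambda$ is
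$$
\mu(\sigma)\propto\exp\Big(-\beta\sum_{x\sim y}\mathbf 1\{\sigma(x)\ne\sigma(y)\}\Big).
$$

**Assumption.** The integer $q\ge2$ and the number $\beta$ are fixed, and $L\to\infty$. Either $\beta>\beta_c$, or $\beta=\beta_c$ and $q>4$.

Put $v=e^\beta-1$. The Edwards–Sokal measure on pairs consisting of a spin configuration $\sigma$ and a set $\omega$ of *open* edges is
$$
\mathbf P(\sigma,\omega)\propto v^{|\omega|}\,\mathbf 1\{\sigma\text{ is constant on each open cluster}\}.
$$
Its marginals are $\mu$ and the random-cluster measure $\phi(\omega)\propto v^{|\omega|}q^{\mathsf k(\omega)}$, where $\mathsf k$ counts clusters. Given $\omega$, the clusters receive independent uniform colours. Given $\sigma$, the monochromatic edges are open independently with probability $1-e^{-\beta}$.

The dual configuration $\omega^*$ consists of the duals of the closed edges. *Dual* paths and clusters are those of $\omega^*$.

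### 2.3. Dynamics

A *Glauber dynamics* is a $\mu$-reversible Markov process that changes one spin at a time. We assume that the rates of all single-spin changes lie between two positive constants and are invariant under permutations of the colours. The Metropolis and heat-bath dynamics are examples. We denote the Dirichlet form by $D(f)$.

The *Swendsen–Wang dynamics* samples $\omega$ given $\sigma$, and then a new $\sigma$ given $\omega$. We perform these steps at rate one. The Dirichlet form is
$$
D^{\rm SW}(f)=\mathbf E\big[\operatorname{Var}(f(\sigma)\mid\omega)\big].
$$

For either dynamics, $t_{\rm rel}$ is the inverse spectral gap and $t_{\rm mix}$ is the total variation mixing time. Since $\min\mu\ge e^{-CL^2}$,
$$
c\,t_{\rm rel}\le t_{\rm mix}\le CL^2\,t_{\rm rel}.\tag{2.1}
$$

## 3. Main Result

### 3.1. Surface tension and free energy barrier

Let $\phi^1$ be the wired random-cluster measure on $\mathbb G$, and let $u$ be a dual vertex. The *surface tension* is
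$$
\tau=\lim_{n\to\infty}-\frac1n\log\phi^1\big(\text{a dual path joins }u\text{ to }u+(n,0)\big).
$$
The limit exists by the FKG inequality. It is positive under our assumption (Section 4.2). Define $\Gamma$ by (1.1).

**Theorem 3.1 (Arrhenius law).** *For every Glauber dynamics,*
$$
\lim_{L\to\infty}\frac1L\log t_{\rm rel}=\lim_{L\to\infty}\frac1L\log t_{\rm mix}=\Gamma .
$$
*If $\beta=\beta_c$, the same holds for the Swendsen–Wang dynamics. In that case, on the diagonal lattice,*
$$
\Gamma=2\lambda+4\sum_{k=1}^\infty\frac{(-1)^k}{k}\tanh(k\lambda),\qquad\text{where }\lambda>0,\ \cosh\lambda=\frac{\sqrt q}2.\tag{3.1}
$$

For the remaining values of $(q,\beta)$, mixing is known to be subexponential; see [LS, GL] and the references there. So the rate is now identified for all parameters.

The function $\beta\mapsto\tau$ is nondecreasing and is an infimum of continuous finite-volume quantities. It is therefore right-continuous. For $q>4$, the rate thus takes three different values at $\beta_c-$, $\beta_c$ and $\beta_c+$, namely $0$, $\tau(\beta_c)$ and $2\tau(\beta_c)$.

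### 3.2. Concentration of Gibbs measure

The set of phases is $\mathcal S=\Omega$ if $\beta>\beta_c$, and $\mathcal S=\Omega\cup\{0\}$ if $\beta=\beta_c$. Throughout the article,
$$
\ell=\lfloor L^{1/4}\rfloor .
$$
Let $\mathcal O_0$ be the event that all open clusters have diameter at most $\ell$. If instead all dual clusters have diameter at most $\ell$, then exactly one open cluster has larger diameter. For $a\in\Omega$, let $\mathcal O_a$ be the event that this happens and that this cluster has colour $a$.

The *valleys* are the disjoint sets
$$
\mathcal V_a=\{\sigma:\mathbf P(\mathcal O_a\mid\sigma)\ge2/3\},\qquad a\in\mathcal S.
$$
Since $1-e^{-\beta}>1/2$, the ground state of colour $a$ lies in $\mathcal V_a$ for large $L$.

**Theorem 3.2.** *For every $a\in\mathcal S$, we have $\mu(\mathcal V_a)\to1/|\mathcal S|$ and $\mathbf P(\mathcal O_a\,\triangle\,\{\sigma\in\mathcal V_a\})\to0$.*

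At $\beta_c$ and for large $q$, these weights go back to [BKM].

### 3.3. Transition times and Markov chain convergence

Write $\mathbb P_a$ and $\mathbb E_a$ for the process $(\sigma_t)_{t\ge0}$ started from $\mu(\cdot\mid\mathcal V_a)$. Let $\mathcal T_b$ be the hitting time of $\mathcal V_b$.

**Theorem 3.3.** *Let $a,b\in\mathcal S$ be distinct. For every Glauber dynamics,*
$$
\frac1L\log\mathbb E_a[\mathcal T_b]\to\Gamma,\qquad\text{and}\qquad\frac1L\log\mathcal T_b\to\Gamma\quad\text{in }\mathbb P_a\text{-probability}.
$$
*If $\beta=\beta_c$ and $0\in\{a,b\}$, the same holds for the Swendsen–Wang dynamics.*

Our last result is a model reduction in the spirit of [BL]. We define a label $\Psi$ and a probability measure $\pi$ on labels.

- If $\beta>\beta_c$, set $\Psi=a$ on $\mathcal V_a$, and let $\pi$ be uniform on $\Omega$.
- If $\beta=\beta_c$, set $\Psi=\mathrm{dis}$ on $\mathcal V_0$ and $\Psi=\mathrm{ord}$ on the other valleys. Let $\pi(\mathrm{dis})=\frac1{q+1}$ and $\pi(\mathrm{ord})=\frac q{q+1}$.

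Outside the valleys, $\Psi$ takes an extra value.

**Theorem 3.4.** *Consider a Glauber dynamics or, if $\beta=\beta_c$, the Swendsen–Wang dynamics. There is a sequence $\theta_L=e^{(\Gamma+o(1))L}$ such that, under each $\mathbb P_a$, the finite-dimensional distributions of $(\Psi(\sigma_{t\theta_L}))_{t\ge0}$ converge. The limit is the Markov chain that starts from the label of $\mathcal V_a$ and is resampled from $\pi$ at rate one.*

### 3.4. Outlook of the article

Section 4 collects equilibrium facts. Section 5 estimates the cost of cutting the torus, and Section 6 proves Theorem 3.2. Sections 7 and 8 contain the two matching bounds. Section 9 completes the proofs.

## 4. Preliminaries

**Notation 4.1.** The constants $c,C>0$ depend only on $q$, $\beta$ and the rates, and $L$ is large. We write $A\lesssim B$ if $A\le e^{o(L)}B$, uniformly in all positions, boundary conditions and functions involved. We write $A\approx B$ if $A\lesssim B$ and $B\lesssim A$.

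A *band* is the part of a torus where the first coordinate $x_1$ lies in a given interval. A *circuit* is a cycle that winds once around a band. A *crossing* of a rectangle is a curve inside it that joins two opposite sides.

A rectangle with integer corners has an open crossing in one direction if and only if it has no dual crossing in the other. The same alternative holds between circuits and horizontal crossings of a band.

### 4.1. Standard properties

We freely use the FKG inequality, finite energy, the domain Markov property and the comparison of boundary conditions [Gr]. In particular, wiring vertices increases a random-cluster measure, and deleting edges decreases it. We also use the following facts.

**(P1)** Condition $\mathbf P$ on the spins outside a vertex set $W$. The spins in $W$ and the edges meeting $W$ are then independent of the other edges. The law of the edges meeting $W$ is the wired measure, conditioned on the decreasing event that boundary vertices of different colours are not joined. Hence decreasing events are at least as likely as under the wired measure.

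**(P2)** Deleting $n$ edges or wiring $n$ vertices changes a partition function by a factor between $e^{-Cn}$ and $e^{Cn}$.

**(P3)** The leftmost circuit of a given type in a band is determined by the variables on it and to its left. The same holds for vertical crossings of a rectangle. We may therefore condition on outermost circuits or crossings and apply the Markov property between them.

A *cross* is a cluster containing two homologically independent cycles. The configuration $\omega$ has a cross, necessarily unique, if and only if all dual cycles are contractible. Let $g(\omega)$ be the indicator of this event. On a torus with edge set $E$, Euler's formula gives
$$
v^{|\omega|}q^{\mathsf k(\omega)}=(v/\sqrt q)^{|E|}\,(q/v)^{|\omega^*|}q^{\mathsf k(\omega^*)}\,q^{g(\omega)-g(\omega^*)}.\tag{4.1}
$$
Thus the law of $\omega^*$ is within a constant factor of the random-cluster measure with edge weight $q/v$. Note that $q/v=v=\sqrt q$ at $\beta_c$.

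### 4.2. Connectivity estimates

We rely on two deep results.

**(E1)** ([BDC] and [DRT, Theorem 1.2]) Let $\beta>\beta_c$. For edge weight $q/v$ and arbitrary boundary conditions, the centre of a box of radius $n$ is joined to its boundary with probability at most $e^{-cn}$. Equivalently, this bound holds for dual paths when the edge weight is $v$.

**(E2)** ([DGHMT, Theorems 1.1 and 1.2]) Let $\beta=\beta_c$ and $q>4$. Under the free measure on $\mathbb Z^2$, connection probabilities decay exponentially. The probability that $0$ is joined to $(n,n)$ is $e^{-(2\gamma+o(1))n}$, where $\gamma=\lambda+2\sum_{k\ge1}\frac{(-1)^k}k\tanh(k\lambda)$.

These give $\tau>0$. By self-duality, (E2) also shows that $\tau$ equals the right-hand side of (3.1) on the diagonal lattice.

**Lemma 4.2.** *Let $\psi$ be a random-cluster measure on a finite graph.*

1. *Let the edge weight be $q/v$, and let the vertex set $W$ span a copy of a subgraph of $\mathbb G$. Then*
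$$\psi(\text{the cluster of }x\text{ contains }y\text{ and lies in }W)\le e^{-\tau|x-y|}.$$
2. *Let the edge weight be $v$. For each $\varepsilon>0$ there are $r,c_\varepsilon>0$ with the following property. Suppose that the graph contains the $r$-neighbourhood of a vertical segment of length $n$ between two dual vertices. Then, with probability at least $c_\varepsilon e^{-(\tau+\varepsilon)n}$, a dual path follows the segment from end to end within that neighbourhood.*
3. *Let $\beta=\beta_c$, and let the graph contain a rectangle with integer corners, length $n$ and height $h$. The probability that the rectangle has an open horizontal crossing lying between two dual ones is at most $e^{Ch-\tau n}$.*

*Proof.* (1) Let $\phi^*$ be the infinite-volume free measure with edge weight $q/v$. It is the dual of $\phi^1$. By supermultiplicativity, $\phi^*(x\leftrightarrow x+(n,0))\le e^{-\tau n}$.

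By symmetry, assume that $|x-y|=|x_1-y_1|$. Let $x'$ be the mirror image of $x$ in the vertical line through $y$. By FKG,
$$
\phi^*(x\leftrightarrow y)^2\le\phi^*(x\leftrightarrow x')\le e^{-2\tau|x-y|}.
$$
Now reveal, under $\psi$, the clusters of all vertices outside $W$. The remaining edges have a free law, which is dominated by $\phi^*$.

(2) Choose $n_0$, and then a box, such that under the wired measure on the box a dual path joins $u$ to $u+(0,n_0)$ with probability at least $e^{-(\tau+\varepsilon)n_0}$. Under $\psi$, each translate of this event is at least as likely. Combine $\lfloor n/n_0\rfloor$ translates by FKG, and use finite energy for the remainder.

(3) Close the edges that touch the two vertical sides, at a cost $e^{Ch}$. An open path still joins two vertices within distance one of these sides. Its cluster now lies in the interior of the rectangle, because the dual crossings separate it from the top and bottom. Apply (1) and sum over the $O(h^2)$ pairs of endpoints. ∎

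## 5. Cost of Cutting the Torus

For an integer $j$, let $E_j$ be the set of edges crossing the line $x_1=j+\frac14$. Let $\mathcal C_j$ be the event that they are all closed. Define the bands
$$
B_j=\{|x_1-j|<4\ell\},\qquad A_j^\pm=\{\ell\le\pm(x_1-j)\le3\ell\}.
$$
For $a\in\Omega$, let $\mathcal F_j^a$ be the event that both $A_j^\pm$ contain an open circuit of colour $a$. Let $\mathcal F_j^0$ be the event that both contain a dual circuit.

For $9\ell\le j\le L-9\ell$, the complement of $B_0\cup B_j$ consists of the bands
$$
U_j=\{4\ell\le x_1\le j-4\ell\},\qquad V_j=\{j+4\ell\le x_1\le L-4\ell\}.
$$
A spin pattern $\eta_W$ on a set $W$ also denotes the event $\{\sigma_W=\eta_W\}$. We often use the elementary bound
$$
\mathbf Q(\mathcal C)\le\frac{\mathbf Q(\mathcal C\mid\mathcal F)}{\mathbf Q(\mathcal F\mid\mathcal C)},\tag{5.1}
$$
valid for any probability measure $\mathbf Q$ and events $\mathcal C,\mathcal F$.

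### 5.1. Cutting a pure phase

Let $\varrho\in\{1,2\}$ be the number of edges of $E_0$ per unit length. Let $\phi_s^0$ and $\phi_s^1$ be the free and wired measures on $\mathbb G$ in which the edges of $E_0$ have weight $sv$. For $e\in E_0$, set
$$
\kappa_i=\varrho\int_0^1\phi_s^i(e\text{ is open})\,\frac{ds}s,\qquad i=0,1.
$$
The integrand is at most $v$. By symmetry it does not depend on $e$.

**Lemma 5.1.**

1. *Consider a finite subgraph of $\mathbb G$ containing $\varrho n$ edges of $E_0$. The probability that they are all closed is at most $e^{-\kappa_1n}$ under the wired measure. It is at least $e^{-\kappa_0n}$ under the free measure.*
2. *If $\psi$ is a random-cluster measure on a graph containing the band $\{|x_1-j|<\ell\}$ of $\Lambda$, then $e^{-\kappa_1L}\lesssim\psi(\mathcal C_j)\lesssim e^{-\kappa_0L}$.*
3. *For every spin pattern $\eta$ outside $B_j$ and every $a\in\Omega$,*
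$$
\mathbf P(\mathcal C_j\mid\eta,\mathcal F_j^a)\approx e^{-\kappa_1L},\qquad\mathbf P(\mathcal C_j\mid\eta,\mathcal F_j^0)\approx e^{-\kappa_0L}.
$$
*Also, $\psi(\mathcal C_j\mid\mathcal F_j^0)\approx e^{-\kappa_0L}$ for every random-cluster measure $\psi$ on a graph containing $B_j$.*

*Proof.* Let $E$ be the set of edges to be closed. Let $\psi_s$ be the measure in which their weight is $sv$. Differentiating the partition function in $s$ gives
$$
-\log\psi(E\text{ is closed})=\int_0^1\sum_{e\in E}\psi_s(e\text{ is open})\,\frac{ds}s .
$$
Part (1) follows by comparison with $\phi_s^1$ and $\phi_s^0$.

In (2), $\psi_s(e\text{ is open})$ lies between its values for the free and wired boxes of radius $\ell/2$ around $e$. These converge to the values under $\phi_s^0$ and $\phi_s^1$, and dominated convergence applies.

For (3), condition on the two outermost circuits of the required type and on everything outside them. The edges between them have the wired law in the first case and the free law in the second. Part (2) gives one of the two bounds. For the other, wire the $O(\ell)$ vertices of one horizontal row in the first case, and delete the edges touching that row in the second. This costs $e^{C\ell}$ by (P2). The domain becomes a subgraph of the plane, and (1) applies. ∎

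### 5.2. Cutting below the critical temperature

**Proposition 5.2.** *Let $\beta>\beta_c$. For every spin pattern $\eta$ outside $B_j$,*
$$
e^{-\kappa_1L}\lesssim\mathbf P(\mathcal C_j\mid\eta)\lesssim e^{-(\kappa_1-\tau)L}.
$$
*Moreover, $\mathbf P(\mathcal C_0\cap\mathcal C_j)\lesssim e^{-2\kappa_1L}$ for $9\ell\le j\le L-9\ell$.*

*Proof.* The lower bound follows from (P1) and Lemma 5.1(2).

Given $\mathcal C_0\cap\mathcal C_j$, the four bands $A_0^\pm,A_j^\pm$ contain open circuits with probability $1-o(1)$, by (E1). Four such circuits all have colour $1$ with conditional probability at least $q^{-4}$. The last assertion therefore follows from Lemma 5.1(3) and (5.1) with $\mathcal F=\mathcal F_0^1\cap\mathcal F_j^1$.

It remains to prove the upper bound. Take $j=0$ and $\mathbf Q=\mathbf P(\cdot\mid\eta)$. Fix a large integer $N$. The constants $c,C$ below do not depend on $N$.

**(Step 1) Choice of a scale.** Consider the scales $m=4^i\lfloor\sqrt\ell\rfloor$ for $1\le i\le n$, where $n=\lfloor\frac1{10}\log\ell\rfloor$. All of them are $o(\ell)$. For $0\le r<\lfloor L/(Nm)\rfloor$, let $I_r=[rNm,(r+1)Nm-1]$. Call $r$ *good at scale $m$* if both rectangles
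$$
[-2m,-m]\times I_r\qquad\text{and}\qquad[m,2m]\times I_r
$$
have open vertical crossings. Otherwise call it *bad*.

If $r$ is bad, some dual vertex next to one of the segments $\{\pm\frac32m\}\times I_r$ is joined by a dual path to distance $m/4$. Consider the free random-cluster measure on $B_0$, and condition on all edges farther than $m/3$ from these segments. By (E1), the event has conditional probability at most $e^{-cm}$.

These neighbourhoods are disjoint for different scales and for non-adjacent indices. Hence the probability that *every* scale has at least $L/(N^2m)$ bad indices is at most
$$
\prod_m2^{L/m}\exp\Big(-cm\cdot\frac L{3N^2m}\Big)\le e^{-c'nL/N^2}.
$$
Under $\mathbf Q(\cdot\mid\mathcal C_0)$, the edges inside $B_0$ have density at most $e^{CL}$ with respect to this free measure. Since $n\to\infty$, the event also has probability $o(1)$ under $\mathbf Q(\cdot\mid\mathcal C_0)$.

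There are only $e^{o(L)}$ ways to choose a scale and a set of indices. So there are a deterministic scale $m$ and a set $J$ with $(1-2/N)L\le|J|Nm\le L$ such that
$$
\mathcal F=\{\text{every }r\in J\text{ is good at scale }m\}
$$
satisfies $\mathbf Q(\mathcal F\mid\mathcal C_0)\gtrsim1$.

**(Step 2) Cost at that scale.** On $\mathcal F$, take for each $r\in J$ the two outermost crossings. Together with two horizontal segments of length at most $4m$, they enclose a domain $G_r$. Condition on these crossings and on all variables not interior to the domains. The domains then carry independent Edwards–Sokal measures.

Fix $r$, and let $a,b$ be the colours of its two crossings. Delete the $O(m)$ edges touching the top and bottom of $G_r$, at a cost $e^{Cm}$. Let $Z(a,b)$ be the resulting partition function. Let $Z'(a,b)$ be the one with $E_0$ deleted as well.

Deleting $E_0$ separates the two crossings, so $Z'(a,b)=Z'(a,a)$ by colour symmetry. By (P2) and Lemma 5.1(1),
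$$
Z'(a,a)\le e^{-\kappa_1Nm+Cm}Z(a,a).
$$
An edge configuration in which the two crossings are not joined has the same weight in $Z(a,b)$ and in $Z(a,a)$. By Lemma 4.2(2) with $\varepsilon=1/N$, and finite energy near the two ends,
$$
Z(a,b)\ge e^{-\tau Nm-Cm}Z(a,a).
$$
Thus the edges of $E_0$ in $G_r$ are all closed with conditional probability at most $e^{-(\kappa_1-\tau-C/N)Nm}$. Multiplying over $r\in J$ gives
$$
\mathbf Q(\mathcal C_0\mid\mathcal F)\le e^{-(\kappa_1-\tau-C/N)L}.
$$
Since $N$ is arbitrary, (5.1) completes the proof. ∎

### 5.3. Wetting at the first-order point

In this subsection and the next, $\beta=\beta_c$. Let $\psi_n$ be the random-cluster measure on the cylinder $\{0\le x_1\le n\}$ of circumference $L$, wired at $x_1=0$ and free at $x_1=n$.

This graph is planar, and its dual is the same cylinder with the two ends exchanged. Hence $\psi_n$ is invariant under duality, combined with a vertical shift by $\frac12$ and a reflection. The reflection is in $x_1=\frac n2+\frac14$ for the straight lattice and in $x_1=\frac n2$ for the diagonal one.

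Put $k=\lfloor\ell^{1/3}\rfloor$. Let $\mathcal W_t$ be the event that the band $\{|x_1-t|\le2k^2\}$ contains a dual circuit.

**Lemma 5.3.**

1. *On an $M\times L$ torus with $M\ge\ell$, the event $\mathcal W_t$ has probability $\gtrsim1$.*
2. *We have $\psi_n(\mathcal W_t)\gtrsim1$ for all integers $t\ge\ell$ and $t+2k^2<n\le L$.*

*Proof.* **(Step 1) The symmetric case.** Let $\psi$ be either the torus measure or $\psi_{2t}$. We claim that
$$
\psi(\mathcal W_t)\ge\delta_L:=\exp(-CLk^{-1}\log k).\tag{5.2}
$$
For $i=1,2,3$, let $R_i=[t-k^2,t+k^2]\times[2ik,2ik+k]$. If $R_i$ has no vertical crossing of either type, then it has horizontal crossings of both types. By Lemma 4.2(3), this happens for all three rectangles with probability at most $e^{Ck-2\tau k^2}=o(1)$.

By translation invariance, $R_1$ therefore has an open or a dual vertical crossing with probability at least $1/4$. We now use self-duality, in the form (4.1) on the torus. It shows that, with probability at least $c$, a dual path runs from the bottom of $R_1$ to its top, up to errors of size one.

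There are $O(k^4)$ pairs of possible endpoints. So some pair $u,u'$ with $|u_2'-u_2-k|\le2$ is joined in this way with probability at least $ck^{-4}$. Reflect in the horizontal line through $u'$ and apply FKG. With probability at least $ck^{-8}$, a dual path in the band then joins $u$ to $u+(0,s)$, where $s=2(u_2'-u_2)$.

Combine $\lfloor L/s\rfloor$ translates of this event by FKG, and close the remaining gap at a cost $e^{Ck}$. The resulting closed path winds once around the band. This proves (5.2), and hence (1).

**(Step 2) Moving the free end.** If $n\le2t$, then $\psi_n$ is dominated by $\psi_{2t}$, and so $\psi_n(\mathcal W_t)\ge\delta_L$.

If $n>2t$, let $t'=\lceil\max(n/2,3t/2)\rceil$. The previous case gives $\psi_n(\mathcal W_{t'})\ge\delta_L$. Condition on the rightmost dual circuit realizing $\mathcal W_{t'}$. The region to its left contains the band of $\mathcal W_t$. The law there is dominated by $\psi_{n'}$, where
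$$
n'=t'+2k^2\le\max(2n/3,\,2t).
$$
Therefore $\psi_n(\mathcal W_t)\ge\delta_L\,\psi_{n'}(\mathcal W_t)$. After $O(\log L)$ iterations we reach the first case. Finally, $\delta_L^{C\log L}=e^{-o(L)}$. ∎

### 5.4. Cutting at the first-order point

**Proposition 5.4.** *Let $\beta=\beta_c$. For every spin pattern $\eta$ outside $B_j$,*
$$
e^{-(\kappa_0+\tau)L}\lesssim\mathbf P(\mathcal C_j\mid\eta)\lesssim e^{-\kappa_0L}.
$$
*Moreover, for $9\ell\le j\le L-9\ell$, for $W\in\{U_j,V_j\}$, and for every $\eta_W$,*
$$
\mathbf P(\mathcal C_j\mid\mathcal C_0,\eta_W)\gtrsim e^{-\kappa_0L}.
$$

*Proof.* Given $\eta$ and $\mathcal C_j$, the two halves of $B_j$ are independent. By (P1), each is dominated by a copy of $\psi_{4\ell}$. Lemma 5.3(2) with $t=2\ell$ gives $\mathbf P(\mathcal F_j^0\mid\eta,\mathcal C_j)\gtrsim1$. The upper bound now follows from (5.1) and Lemma 5.1(3).

For the lower bounds, note that $\mathcal W_{2\ell}\cap\mathcal W_{6\ell}\subset\mathcal F^0_{4\ell}$. By FKG, Lemma 5.3(2) and Lemma 5.1(3),
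$$
\psi_n(\mathcal C_{4\ell})\gtrsim e^{-\kappa_0L}\qquad\text{for }8\ell\le n\le L.\tag{5.3}
$$

Given $\mathcal C_0$ and $\eta_W$, the band $B_j$ lies in a cylinder with prescribed spins at one end and a free boundary at the other. The first end is at distance $4\ell$ from $j$. Hence (P1) and (5.3), or its mirror image, give the last assertion.

Finally, by (P1), it suffices to prove the first lower bound for the wired measure on $B_j$. By Lemma 4.2(2), the band $\{3\ell<x_1-j<4\ell\}$ contains a dual circuit with probability $\gtrsim e^{-\tau L}$. Given the rightmost one, the law to its left is dominated by a translate of $\psi_{8\ell}$. Now apply (5.3). ∎

## 6. Concentration of Gibbs Measure

### 6.1. Absence of long interfaces

**Lemma 6.1.** *For every $a\in\mathcal S$, we have $\mathbf P(\mathcal O_a)\to1/|\mathcal S|$.*

*Proof.* For $\beta>\beta_c$, this follows from (E1), a union bound and colour symmetry.

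Let $\beta=\beta_c$. By (4.1) and colour symmetry, the events $\mathcal O_0,\dots,\mathcal O_q$ have equal probabilities. It remains to show that one of them occurs with high probability.

Consider the loops that separate open clusters from dual clusters. If all loops have diameter at most $\ell$, then all clusters but one lie inside a loop. In that case some $\mathcal O_a$ occurs.

Otherwise, some arc of a loop has a bounding box whose longer side is exactly $\ell$. An open path and a dual path run along the two sides of this arc. Put $m=\ell-4$ and $h=\ell+4$. Up to one of $O(L^2)$ lattice symmetries, the following event occurs:
$$
\mathcal A=\{[0,m]\times[0,h]\text{ has an open horizontal crossing with a dual one above it}\}.
$$
It thus suffices to prove that
$$
\phi(\mathcal A)\le e^{-(\tau/2-o(1))m}.\tag{6.1}
$$

**(Step 1) Transfer matrix.** Let $\mathsf T$ be the Edwards–Sokal transfer matrix from the column $x_1=0$ to the column $x_1=1$. It is indexed by the spin and edge variables lying in a column, and it carries the square root of the weight of each of the two columns.

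This matrix is symmetric and positive semidefinite. Indeed, on the straight lattice the kernel between columns is a tensor power of $(1+v\mathbf 1\{a=b\})_{a,b\in\Omega}$. On the diagonal lattice it has the form $JJ^\top$.

The partition function of the $M\times L$ torus is $Z_M=\operatorname{Tr}\mathsf T^M$. The function
$$
G(s)=\log\operatorname{Tr}\big((\mathsf T/\|\mathsf T\|)^s\big)
$$
is nonnegative, nonincreasing and convex.

Let $M=10\ell$, and let $Z_M'$ be the partition function of the $M\times L$ torus with $E_0$ deleted. By Lemma 5.3(1), FKG and Lemma 5.1(3),
$$
Z_M'\gtrsim e^{-\kappa_0L}Z_M.
$$
On the $nM\times L$ torus, close $n$ equally spaced lines one after another. Lemma 5.1(2) gives
$$
(Z_M')^n\le e^{-n(\kappa_0-o(1))L}Z_{nM}.
$$
Taking $n$-th roots and letting $n\to\infty$, we obtain $Z_M\lesssim\|\mathsf T\|^M$. That is, $G(M)=o(L)$. By convexity,
$$
G(L-m)-G(L)\le\frac m{L-M}\,G(M)=o(m).
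$$

Let $\mathsf A$ be the matrix obtained from $\mathsf T^m$ by keeping only the configurations in $\mathcal A$. Then
$$
\phi(\mathcal A)=\frac{\operatorname{Tr}(\mathsf A\mathsf T^{L-m})}{\operatorname{Tr}\mathsf T^L}\le\frac{\|\mathsf A\|}{\|\mathsf T\|^m}\,e^{o(m)}.\tag{6.2}
$$

**(Step 2) Reflections.** Let $\psi$ be the random-cluster measure on the $2nm\times L$ torus. Let $\mathcal B$ be the event that all $2n$ successive horizontal mirror images of $\mathcal A$ occur. Then
$$
\|\mathsf A\|^{2n}\le\operatorname{Tr}\big((\mathsf A\mathsf A^\top)^n\big)=Z_{2nm}\,\psi(\mathcal B).
$$
Let $\mathcal B'$ be the mirror image of $\mathcal B$ in the line $x_2=0$. The vertical transfer matrix is also positive semidefinite. So the Cauchy–Schwarz inequality for traces gives $\psi(\mathcal B)^2\le\psi(\mathcal B\cap\mathcal B')$.

On $\mathcal B\cap\mathcal B'$, the rectangle $[0,(2n-1)m]\times[-h,h]$ has an open horizontal crossing between two dual ones. By Lemma 4.2(3),
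$$
\psi(\mathcal B)\le e^{Ch-\tau(2n-1)m/2}.
$$
Letting $n\to\infty$ yields $\|\mathsf A\|\le e^{-\tau m/2}\|\mathsf T\|^m$. With (6.2), this proves (6.1). ∎

### 6.2. Proof of Theorem 3.2

Condition on $\omega$. The number of vertices of a given colour in clusters of diameter at most $\ell$ has standard deviation $O(L\ell)=O(L^{5/4})$.

On $\mathcal O_a$ with $a\in\Omega$, the large cluster contains a circuit in every band of width $2\ell$. It therefore has at least $cL^{7/4}$ vertices.

By Lemma 6.1 and Chebyshev's inequality, the following holds with probability $1-o(1)$: a colour $a$ occupies more than $|\Lambda|/q+L^{3/2}$ vertices if and only if $\mathcal O_a$ occurs. Hence each $\mathcal O_a$, $a\in\mathcal S$, agrees up to probability $o(1)$ with an event determined by $\sigma$. This implies that $\mathbf P(\mathcal O_a\mid\sigma)-\mathbf 1_{\mathcal O_a}\to0$ in $L^1$, and both assertions follow. ∎

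## 7. Upper Bound for Relaxation Time

### 7.1. Sweeping the torus

**Lemma 7.1.** *If $B$ is a union of at most two bands of total width at most $20\ell$, then*
$$
\mu\big[\operatorname{Var}(f\mid\sigma_{B^c})\big]\lesssim D(f).
$$

*Proof.* Fix $\sigma_{B^c}$ and order the vertices of $B$ row by row. Every initial segment is joined to the rest of $B$ by $O(\ell)$ edges.

Take two independent samples in $B$ and exchange their spins on an initial segment. This map is a bijection, and it changes the product weight by a factor at most $e^{C\ell}$. Write the difference of $f$ at the two samples as a telescoping sum over initial segments. The Cauchy–Schwarz inequality then gives the claim, with constant $CL^4e^{C\ell}$. ∎

**Lemma 7.2.** *Let $\nu,\nu'$ be probability measures on $\Omega^\Lambda$ with $\nu\le K\mu$. Suppose that*
$$
\nu'(\eta_{U_j})\,\nu(\eta_{V_j})\le K\mu(\eta_{U_j},\eta_{V_j})\tag{7.1}
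$$
*for all $9\ell\le j\le L-9\ell$ and all patterns. Then $\operatorname{Var}_\nu(f)\lesssim K\,D(f)$.*

*Proof.* Let $X\sim\nu$ and $Y\sim\nu'$ be independent. For disjoint sets $U,V$, write
$$
F(U,V)=\mu(f\mid\sigma_U=Y_U,\ \sigma_V=X_V).
$$
With $i=9\ell$ and $i'=L-9\ell$, consider the sequence
$$
f(X),\ F(\emptyset,V_i),\ F(U_i,V_i),\ F(U_i,V_{i+1}),\ F(U_{i+1},V_{i+1}),\ \dots,\ F(U_{i'},V_{i'}),\ F(U_{i'},\emptyset).
$$
Recall that $U_j\subset U_{j+1}$ and $V_{j+1}\subset V_j$. So two consecutive terms are conditional expectations of $f$ given nested sets of spins. The smaller set has a complement $B$ as in Lemma 7.1.

The difference of the two terms is a function of $X$, or of $(Y_{U_j},X_{V_j})$ for some $j$. By the hypotheses, its second moment is at most
$$
K\mu\big[\operatorname{Var}(f\mid\sigma_{B^c})\big]\lesssim K\,D(f).
$$
There are $O(L)$ terms, and the last one is independent of $X$. Hence
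$$
\operatorname{Var}_\nu(f)\le E\big[(f(X)-F(U_{i'},\emptyset))^2\big]\lesssim K\,D(f).\qquad∎
$$

### 7.2. Global and local Poincaré inequalities

For $a\in\mathcal S$, let $\nu_a$ be the law of $\sigma$ under $\mathbf P(\cdot\mid\mathcal O_a)$.

**Proposition 7.3.** *We have*

1. $\operatorname{Var}_\mu(f)\lesssim e^{\Gamma L}D(f)$;
2. $\operatorname{Var}_{\nu_a}(f)\lesssim D(f)$ *for every $a\in\mathcal S$.*

*Proof.* We verify (7.1). Write $U=U_j$, $V=V_j$, $\eta=(\eta_U,\eta_V)$ and $\mathcal C=\mathcal C_0\cap\mathcal C_j$. Given $\mathcal C$, the torus splits into two independent cylinders. Given $\eta$, the bands $B_0$ and $B_j$ are independent. Therefore
$$
\mathbf P(\eta_U\mid\mathcal C)\,\mathbf P(\eta_V\cap\mathcal C)=\mathbf P(\eta\cap\mathcal C)=\mu(\eta)\,\mathbf P(\mathcal C_0\mid\eta)\,\mathbf P(\mathcal C_j\mid\eta).\tag{7.2}
$$

**(Case 1: part (1) for $\beta>\beta_c$)** Take $\nu=\nu'=\mu$. By Proposition 5.2, both $\mathbf P(\mathcal C\mid\eta_U)$ and $\mathbf P(\mathcal C\mid\eta_V)$ are $\gtrsim e^{-2\kappa_1L}\gtrsim\mathbf P(\mathcal C)$. Hence
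$$
\mu(\eta_U)\lesssim\mathbf P(\eta_U\mid\mathcal C),\qquad\mu(\eta_V)\lesssim e^{2\kappa_1L}\,\mathbf P(\eta_V\cap\mathcal C).
$$
Multiply these bounds, and use (7.2) and the upper bound in Proposition 5.2. This gives $\mu(\eta_U)\mu(\eta_V)\lesssim e^{2\tau L}\mu(\eta)$.

**(Case 2: part (1) for $\beta=\beta_c$)** Take $\nu=\mu$, and let $\nu'$ be the law of $\sigma$ given $\mathcal C_0$. This reference measure is in the disordered phase. By Lemma 5.1(2) and Proposition 5.4,
$$
\nu'(\eta_U)=\mathbf P(\eta_U\mid\mathcal C)\,\frac{\mathbf P(\mathcal C_j\mid\mathcal C_0)}{\mathbf P(\mathcal C_j\mid\mathcal C_0,\eta_U)}\lesssim\mathbf P(\eta_U\mid\mathcal C),
$$
$$
\mu(\eta_V)=\frac{\mathbf P(\eta_V\cap\mathcal C)}{\mathbf P(\mathcal C_0\mid\eta_V)\,\mathbf P(\mathcal C_j\mid\mathcal C_0,\eta_V)}\lesssim e^{(2\kappa_0+\tau)L}\,\mathbf P(\eta_V\cap\mathcal C).
$$
By Proposition 5.4 again, the right-hand side of (7.2) is $\lesssim e^{-2\kappa_0L}\mu(\eta)$. Hence $\nu'(\eta_U)\mu(\eta_V)\lesssim e^{\tau L}\mu(\eta)$.

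**(Case 3: part (2))** Take $\nu=\nu'=\nu_a$. By Lemma 6.1, $\nu_a\le C\mu$. Let $\mathcal F=\mathcal F_0^a\cap\mathcal F_j^a$, and note that $\mathcal O_a\subset\mathcal F$. Put $\kappa=\kappa_0$ if $a=0$, and $\kappa=\kappa_1$ otherwise. By Lemma 5.1(3),
$$
\mathbf P(\eta\cap\mathcal F)\approx e^{2\kappa L}\,\mathbf P(\eta\cap\mathcal F\cap\mathcal C).
$$
The event $\mathcal F$ is the intersection of one event in each of the two cylinders. So the right-hand side is a function of $\eta_U$ times a function of $\eta_V$. Consequently,
$$
\nu_a(\eta_U)\,\nu_a(\eta_V)\le C\,\mathbf P(\eta_U\cap\mathcal F)\,\mathbf P(\eta_V\cap\mathcal F)\approx\mathbf P(\mathcal F)\,\mathbf P(\eta\cap\mathcal F)\le\mu(\eta).
$$

In each case, Lemma 7.2 concludes the proof. ∎

## 8. Upper Bound for Capacities

### 8.1. Construction of test functions

Call a function of $(\sigma,\omega)$ *admissible* if it does not depend on the colours of the isolated vertices. Call an event admissible if its indicator is. For an event $\mathcal G$, let $\partial\mathcal G$ be the event that closing some open edge changes $\mathbf 1_{\mathcal G}$.

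**Lemma 8.1.** *For every function $f$ of $\sigma$,*
$$
D(f)\le CL^2D^{\rm SW}(f).\tag{8.1}
$$
*If $\mathcal G$ is admissible and $f=\mathbf P(\mathcal G\mid\sigma)$, then $D(f)\le CL^4\,\mathbf P(\partial\mathcal G)$. If $\mathcal G$ depends only on $\omega$, then also $D^{\rm SW}(f)\le CL^2\,\mathbf P(\partial\mathcal G)$.*

*Proof.* Given $\sigma$, a vertex $x$ is isolated with probability at least $e^{-4\beta}$. Recolouring an isolated vertex preserves $\mathbf P$ and every admissible function $h$. Write $\sigma^{x,a}$ for $\sigma$ with $x$ recoloured by $a$. Then
$$
D(f)\le C\sum_{x,a}\mathbf E\big[(f(\sigma^{x,a})-f(\sigma))^2\,;\,x\text{ is isolated}\big]\le CL^2\,\mathbf E[(f-h)^2].
$$
The choice $h=\mathbf E[f\mid\omega]$ gives (8.1).

Now let $h=\mathbf 1_{\mathcal G}$ and $f=\mathbf E[h\mid\sigma]$. The edges are independent given $\sigma$, so the Efron–Stein inequality gives
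$$
\mathbf E[(f-h)^2]\le CL^2\,\mathbf P(\partial\mathcal G).
$$
If $h$ depends only on $\omega$, then $D^{\rm SW}(f)\le\mathbf E[(f-h)^2]$. ∎

**Proposition 8.2.** *For every $a\in\mathcal S$, there is an admissible event $\mathcal G_a$ that contains $\mathcal O_a$, is disjoint from $\mathcal O_b$ for $b\neq a$, and satisfies*
$$
\mathbf P(\partial\mathcal G_a)\lesssim e^{-\Gamma L}.
$$
*If $\beta=\beta_c$, the event $\mathcal G_0$ depends only on $\omega$.*

### 8.2. Proof of Proposition 8.2 at the first-order point

Let $\mathcal G_0$ be the event that all open clusters have diameter at most $L-2$.

A cluster of diameter $d\le L-2$ avoids some horizontal line and some vertical line with integer coordinates. Removing these two lines leaves a subgraph of the plane. Apply Lemma 4.2(1), and sum over the two lines and over pairs of vertices at distance $d$. For the random-cluster measure $\psi$ on any subgraph of the torus, we get
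$$
\psi(\text{the cluster of }x\text{ has diameter }d)\le L^Ce^{-\tau d},\qquad d\le L-2.\tag{8.2}
$$

Suppose that $\omega\in\mathcal G_0$ and that opening an edge $xy$ leads out of $\mathcal G_0$. An edge within one cluster cannot do this. It could change the diameter only by creating a non-contractible cycle, and that requires diameter at least $L-1$. So $x$ and $y$ lie in distinct clusters, whose diameters satisfy $d_1+d_2\ge L-3$.

Apply (8.2) to the first cluster. Then apply it to the second, in the graph that remains after the first is revealed. Summing over $xy$, $d_1$ and $d_2$, and using finite energy, gives
$$
\mathbf P(\partial\mathcal G_0)\le L^Ce^{-\tau L}.
$$

For $a\in\Omega$, let $\mathcal G_a$ be the event that all dual clusters have diameter at most $L-2$ and that the open cross has colour $a$. If an edge is closed and the first condition still holds, then the cross keeps its colour. The bound on $\mathbf P(\partial\mathcal G_a)$ therefore follows from the previous one and (4.1). The required inclusions are immediate. ∎

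### 8.3. Proof of Proposition 8.2 below the critical temperature

Put $K=3\ell$, $n=\lfloor L/K\rfloor$ and $\varepsilon=1/\log L$. Consider the $n\times n$ array of disjoint squares
$$
[iK,(i+1)K-1]\times[jK,(j+1)K-1],\qquad0\le i,j<n.
$$
A square is *regular* if it has open crossings in both directions. These crossings share one colour, which we call the colour of the square.

A row or column of the array is an *$a$-bridge* if all its regular squares have colour $a$. It is a *bridge* if it is an $a$-bridge for some $a$. Define
$$
\mathcal G_a=\{\text{at least }\varepsilon n\text{ columns are }a\text{-bridges}\}.
$$
This event is admissible. On $\mathcal O_b$, all squares are regular and have colour $b$, so the required inclusions hold.

**(Step 1) Structure of the boundary.** We claim that one of the following occurs on $\partial\mathcal G_a$:

(i) at least $\varepsilon^2n^2/2$ squares are irregular;

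(ii) fewer than $(q+1)\varepsilon n$ columns are bridges, or fewer than $(q+1)\varepsilon n$ rows are bridges.

An edge affects at most one square. So on $\partial\mathcal G_a$, the number of columns that are $a$-bridges is within one of $\varepsilon n$.

Suppose that (ii) fails. Then at least $\varepsilon n$ columns are $b$-bridges for some $b\ne a$. Also, at least $\varepsilon n$ rows are $b'$-bridges for some $b'$. The colour $b'$ differs from $a$ or from $b$. A square lying in two bridges of different colours is irregular. Hence (i) holds.

**(Step 2) Event (i).** An irregular square has a dual crossing. Apply (E1) to a well-separated subfamily of the irregular squares. The probability of (i) is at most
$$
2^{n^2}e^{-cK\varepsilon^2n^2}\le e^{-L^{3/2}}.
$$

**(Step 3) Event (ii).** By symmetry, it suffices to consider columns. Suppose that column $i$ is not a bridge. Then the band $S=\{iK\le x_1\le(i+1)K-1\}$ has two open horizontal crossings of different colours. They divide $S$ into two parts, each of which contains a dual horizontal crossing.

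Let $S^*$ be the graph formed by the duals of the edges of $S$. We have found two distinct clusters of $\omega^*$ in $S^*$, each joining the two sides. By (4.1), at the price of one constant factor, we may assume that $\omega^*$ has the random-cluster law with edge weight $q/v$.

Let $\psi$ be the measure on $S^*$ with this edge weight and with both sides wired together. Let $p$ be its probability of a horizontal crossing. We first show that
$$
p\le e^{-(\tau-o(1))K}.\tag{8.3}
$$
Put $r=\lfloor\sqrt K\rfloor$. A crossing contains a path of diameter at least $K-5r$ inside one of $L$ rectangles $R$. These rectangles have height at most $K+1$ and are at distance $2r$ from the sides of the band.

Condition on the edges of $R$. By (E1), with probability at least $1/2$, no cluster that meets $R$ reaches distance $2r$ from it. Lemma 4.2(1) then gives $p\le L^Ce^{-\tau(K-5r)}$, which is (8.3).

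Now condition on all edges outside $S^*$, and reveal the cluster in $S^*$ of a vertex on its left side. The unrevealed edges are still dominated by $\psi$. So two distinct crossing clusters exist with conditional probability at most
$$
CLp^2\le e^{-(2\tau-o(1))K}.
$$
The $n$ bands are edge-disjoint. Hence the probability of (ii) is at most
$$
C\,2^n\exp\big(-(2\tau-o(1))\,K\,(1-(q+1)\varepsilon)\,n\big)=e^{-(2\tau-o(1))L}.\qquad∎
$$

## 9. Proof of Main Results

Let $f_a=\mathbf P(\mathcal G_a\mid\sigma)$. By the definition of the valleys, $f_a\ge2/3$ on $\mathcal V_a$, and $f_a\le1/3$ on all other valleys. By Lemma 8.1 and Proposition 8.2,
$$
D(f_a)\lesssim e^{-\Gamma L},\qquad\text{and}\qquad D^{\rm SW}(f_0)\lesssim e^{-\Gamma L}\quad\text{if }\beta=\beta_c.\tag{9.1}
$$
By (8.1), Proposition 7.3 also holds with $D^{\rm SW}$ in place of $D$.

**Proof of Theorem 3.1.** Proposition 7.3(1) gives $t_{\rm rel}\lesssim e^{\Gamma L}$. Theorem 3.2 gives $\operatorname{Var}_\mu(f_a)\ge c$, so (9.1) yields $t_{\rm rel}\gtrsim e^{\Gamma L}$. The statement on $t_{\rm mix}$ follows from (2.1). Formula (3.1) was obtained in Section 4.2. ∎

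**Proof of Theorem 3.3.** From any initial state, the process lies in $\mathcal V_b$ at time $Ct_{\rm mix}$ with probability at least $c$. Hence $\mathbb E_a[\mathcal T_b]\le Ct_{\rm mix}\lesssim e^{\Gamma L}$.

For the lower bound, recall that the capacity between two sets is the stationary rate of passages from the first to the second [BdH]. Let $\mathcal V_a'$ be the union of the valleys other than $\mathcal V_a$. By the Dirichlet principle, the capacity between $\mathcal V_a$ and $\mathcal V_a'$ is at most $9D(f_a)$. Thus
$$
\mathbb P_a(\mathcal T_b\le t)\le\frac{9t\,D(f_a)}{\mu(\mathcal V_a)}\lesssim t\,e^{-\Gamma L}.\tag{9.2}
$$
For the Swendsen–Wang dynamics, use $D^{\rm SW}(f_0)$ in the same way. These two bounds imply both assertions. ∎

**Proof of Theorem 3.4.** Let $P_t$ be the semigroup, and let $h$ be a function of $\Psi$ with $|h|\le1$. By the spectral theorem, the Dirichlet form of $P_th$ is at most $1/t$.

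Apply Proposition 7.3(2) and Theorem 3.2. Uniformly in $t\ge e^{\Gamma L/2}$, the function $P_th$ is within $o(1)$ in $L^2(\mu)$ of a function that is constant on each valley. At $\beta_c$, these constants agree on the ordered valleys by colour symmetry. Hence
$$
\big\|P_th-\mu(P_th\mid\Psi)\big\|_{L^2(\mu)}\to0.
$$

Let $M_t$ be the matrix of conditional probabilities of $\Psi(\sigma_t)$ given $\Psi(\sigma_0)$, for the stationary process. Consider finitely many times with gaps at least $e^{\Gamma L/2}$. By the Markov property and induction, the joint law of the labels at these times is given, up to $o(1)$, by products of the matrices $M_t$. In particular,
$$
M_{s+t}=M_sM_t+o(1)\qquad\text{for }s,t\ge e^{\Gamma L/2}.
$$

Let $R(t)$ be the stationary autocorrelation coefficient of $\mathbf 1_{\mathcal V_1}$ if $\beta>\beta_c$, and of $\mathbf 1_{\mathcal V_0}$ if $\beta=\beta_c$. By symmetry, stationarity and Theorem 3.2, for all labels $x,y$ of valleys,
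$$
M_t(x,y)=\pi(y)+\big(\mathbf 1\{x=y\}-\pi(y)\big)R(t)+o(1).
$$
It follows that $R(s+t)=R(s)R(t)+o(1)$ in the same range of $s$ and $t$.

By reversibility, $R$ decreases continuously from $1$ to $0$. Define $\theta_L$ by $R(\theta_L)=e^{-1}$. Since $R(t)\le e^{-t/t_{\rm rel}}$, we have $\theta_L\le t_{\rm rel}$. On the other hand, (9.2) gives $\theta_L\gtrsim e^{\Gamma L}$. Therefore $\theta_L=e^{(\Gamma+o(1))L}$.

Approximate multiplicativity now yields $R(t\theta_L)\to e^{-t}$ for rational $t>0$. Monotonicity extends this to all $t>0$. So $M_{t\theta_L}$ converges to the transition matrix of the stated chain. Finally, by colour symmetry, conditioning on $\sigma_0\in\mathcal V_a$ gives the label process the same law as conditioning on the label of $\mathcal V_a$. ∎

## References

[BCT] C. Borgs, J. Chayes, P. Tetali, Tight bounds for mixing of the Swendsen–Wang algorithm at the Potts transition point. *Probab. Theory Related Fields* 152 (2012).

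[BDC] V. Beffara, H. Duminil-Copin, The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$. *Probab. Theory Related Fields* 153 (2012).

[BdH] A. Bovier, F. den Hollander, *Metastability: A Potential-Theoretic Approach*. Springer, 2015.

[BGN] G. Bet, A. Gallo, F. R. Nardi, Critical configurations and tube of typical trajectories for the Potts and Ising models with zero external field. arXiv:2102.06194.

[BJ] C. Borgs, W. Janke, An explicit formula for the interface tension of the 2D Potts model. *J. Physique I* 2 (1992).

[BKM] C. Borgs, R. Kotecký, S. Miracle-Solé, Finite-size scaling for Potts models. *J. Stat. Phys.* 62 (1991).

[BL] J. Beltrán, C. Landim, Tunneling and metastability of continuous time Markov chains. *J. Stat. Phys.* 140 (2010).

[BN] B. A. Berg, T. Neuhaus, Multicanonical ensemble: a new approach to simulate first-order phase transitions. *Phys. Rev. Lett.* 68 (1992).

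[CGMS] F. Cesi, G. Guadagni, F. Martinelli, R. H. Schonmann, On the two-dimensional stochastic Ising model in the phase coexistence region near the critical point. *J. Stat. Phys.* 85 (1996).

[DGHMT] H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu, V. Tassion, Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$. *Ann. Sci. Éc. Norm. Supér.* 54 (2021).

[DGO] M. Dober, A. Glazman, S. Ott, Discontinuous transition in 2D Potts: I. Order-disorder interface convergence. Preprint, 2025.

[DRT] H. Duminil-Copin, A. Raoufi, V. Tassion, Sharp phase transition for random-cluster and Potts models via decision trees. *Ann. of Math.* 189 (2019).

[GG] S. Ganguly, R. Gheissari, Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180.

[GL] R. Gheissari, E. Lubetzky, Mixing times of critical two-dimensional Potts models. *Comm. Pure Appl. Math.* 71 (2018).

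[Gr] G. Grimmett, *The Random-Cluster Model*. Springer, 2006.

[GS] R. Gheissari, A. Sinclair, Low-temperature Ising dynamics with random initializations. arXiv:2106.11296.

[JS] M. Jerrum, A. Sinclair, Approximating the permanent. *SIAM J. Comput.* 18 (1989).

[KoS] R. Kotecký, S. Shlosman, First-order phase transitions in large entropy lattice models. *Comm. Math. Phys.* 83 (1982).

[KS] S. Kim, I. Seo, Metastability of Ising and Potts models without external fields in large volumes at low temperatures. arXiv:2109.13583.

[LS] E. Lubetzky, A. Sly, Critical Ising on the square lattice mixes in polynomial time. *Comm. Math. Phys.* 313 (2012).

[Ma] F. Martinelli, On the two-dimensional dynamical Ising model in the phase coexistence region. *J. Stat. Phys.* 76 (1994).

[MMRS] A. Messager, S. Miracle-Solé, J. Ruiz, S. Shlosman, Interfaces in the Potts model II: Antonov's rule and rigidity of the order disorder interface. *Comm. Math. Phys.* 140 (1991).

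[NZ] F. R. Nardi, A. Zocca, Tunneling behavior of Ising and Potts models in the low-temperature regime. *Stochastic Process. Appl.* 129 (2019).

[Ul] M. Ullrich, Comparison of Swendsen–Wang and heat-bath dynamics. *Random Structures Algorithms* 42 (2013).
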